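\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Ex}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}

\begin{document}

\title{\bf Islands of stability perturb the standard map isentropically:
a proof for large $K$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}Abstract\end{center}

\noindent We study the measure $\mu$ of the main chaotic domain of the standard
map, its Lyapunov exponent $L$, and the dynamical entropy, at large values of
the stochasticity parameter $K$. Shevchenko observed numerically that islands
of stability disturb $\mu$ and $L$ but hardly affect $\mu L$. We prove this in
asymptotic form. With no parameter excluded,
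$\mu L=\ln(K/2)+o(K^{-2}\ln K)$, whereas
$L=\ln(K/2)+(1-\mu)\ln K+o(K^{-2}\ln K)$. Near every large multiple of $2\pi$,
the quantity $K^2(1-\mu)$ rises from $o(1)$ to at least a positive constant and
falls back. The best previous rigorous estimate of the entropy was $\ln K+O(1)$.

\bigskip

The standard map
\[
y_{j+1}=y_j+K\sin x_j,\qquad x_{j+1}=x_j+y_{j+1}\pmod{2\pi}
\]
is the usual local model of a chaotic layer, and the simplest setting in which
chaos coexists with regular islands~\cite{C79}. Let $\lambda(z)$ be the maximum
Lyapunov exponent of the orbit of a point $z$ of the torus. By Pesin's
formula~\cite{P77}, the dynamical entropy $h$ is the mean of $\lambda$ with
respect to normalized area. A chaotic domain of measure $\mu$ and exponent $L$
contributes $\mu L$ to it.

Shevchenko~\cite{S04} computed $\mu$ and $L$ for the main chaotic domain. He
found that when an island appears and decays, $\mu$ dips and $L$ peaks, while
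$\mu L$ stays close to a smooth curve. He called such perturbations isentropic.
He gave a heuristic explanation for the decay of an island and noted that it
does not cover the growth. The islands in question have area of order
$K^{-2}$~\cite{GL00}, so the expected peaks of $L$ have height $K^{-2}\ln K$.
To establish the effect, one must determine the entropy with a smaller error
than this, and do so at the resonant values of $K$.

Chirikov's value $\ln(K/2)$~\cite{C79} and its correction of order
$K^{-2}$~\cite{S04,TL07} rest on heuristic and numerical arguments. Upper
bounds for $h$ and the use of the Thouless formula appear in
Knill~\cite{K99}, and lower bounds in the presence of noise in~\cite{BXY17}.
Positivity of $h$ for all large $K$ was proved only recently, in a preprint by
OpenAI~\cite{O26}. Slijep\v{c}evi\'c~\cite{Sl26} then proved that, for an
absolute constant $C$ and all sufficiently large $K$,
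\begin{equation}\label{apriori}
\ln(K+4)-C\le h\le\ln(K+4).
\end{equation}
We use (\ref{apriori}) as a starting estimate. Put $a=a(K)=K(K-\pi n)$, where
$n$ is the integer nearest to $K/\pi$.

\begin{theorem}
As $K\to\infty$ through all real values, the following hold.

(i) $-o(K^{-2}\ln K)\le h-\ln(K/2)\le CK^{-2}$.

(ii) The map has an ergodic component $\Sigma$, the main chaotic domain, of
measure $\mu=1-O(K^{-2})$. Its Lyapunov exponent $L$ satisfies
\[
\mu L=\ln\frac K2+o\Bigl(\frac{\ln K}{K^2}\Bigr),\qquad
L=\ln\frac K2+(1-\mu)\ln K+o\Bigl(\frac{\ln K}{K^2}\Bigr).
\]

(iii) If $n$ is even and $1/2\le a\le3/2$, then $1-\mu\ge cK^{-2}$ with $c>0$.
If $a\le-9$, or if $|a|\to\infty$, then $1-\mu=o(K^{-2})$.
\end{theorem}

Take $n$ even and let $a$ pass through $-9$, $1$ and $\sqrt{\ln K}$. Then $L$
rises by at least a constant times $K^{-2}\ln K$ and comes back. In particular,
$L(K)$ is not monotone on any half-line. The variation of $\mu L$, and of $h$,
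over the same passage is a vanishing fraction of that of $L$.

Lemmas \ref{scarce}--\ref{bridge} below are versions of the cancellation,
truncation and bridge estimates of~\cite{O26}, which are also the basis
of~\cite{Sl26}. From~\cite{O26} we take the ideas of matched scales, comparison
with a polynomial, nested covers, transverse families of curves, and hyperbolic
geometry of matrix products. We need different statements and prove them in
full. Time will be measured by the local expansion, so that long visits to the
vicinity of an island cost little. Each step of cancellation will be shown to
cost a power of $K$. The passage across scales (Lemma~\ref{scales}) and the
analysis of the critical points (Lemmas \ref{henon}--\ref{mean}) are the other
new parts.

\medskip

Let us fix the notation. Write $\Pb,\Ex$ for normalized area and its mean, and
put $\Lambda=\ln K$. The angles obey $x_{j+1}+x_{j-1}=\phi(x_j)$, where
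$\phi(x)=2x+K\sin x$. Two consecutive angles are independent and uniform, and
time reversal preserves the law of the sequence. Put $v_j=2+K\cos x_j$. This
variable has density $\pi^{-1}(K^2-(v-2)^2)^{-1/2}$, and
\[
\Ex\ln|v_0|=\ln(K/2),\qquad \Ex(1+v_0^2)^{-1}=O(1/K).
\]
Tangent vectors are the solutions of $(Hu)_j:=v_ju_j-u_{j-1}-u_{j+1}=0$. Let
$T_{k,j}\in SL(2,\mathbb R)$ carry the pair $U_k=(u_k,u_{k-1})$ to $U_j$. Let
$D(k,j)$ be the determinant of $H$ on the sites strictly between $k$ and $j$.
It equals $\partial x_j/\partial x_{k+1}$ at fixed $x_k$. The entries of
$T_{k,j}$ are $\pm D(k',j')$ with $k'\in\{k-1,k\}$ and $j'\in\{j-1,j\}$.

Put $\delta=10^{-8}$, $\beta=\delta/10$ and $\theta=\delta/40$. Two more
absolute constants, $N$ and $\eta$, are fixed in Lemma~\ref{scales}. After them
we choose large constants $V$, $A_0$, $A$, in this order, with
$\ln V\ge4/\eta$ and $A\ge20/\eta$. Finally $K$ is taken large. Positive
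constants $c,C$ never depend on $K$. In Lemmas \ref{count}--\ref{bridge} they
do not depend on $A$.

Give site $j$ the \emph{weight} $w_j=\frac12\ln(v_j^2+V^2)$, and put
$W(k,j)=\sum_{k\le i<j}w_i$. Then
\[
1\le\ln V\le w_j\le\Lambda+1,\qquad \|T_{k,j}^{\pm1}\|\le e^{W(k,j)},\qquad
\bar w:=\Ex w_0=\ln(K/2)+O(1/K).
\]
A site is \emph{strong} if $|v_j|\ge K^{0.99}$ and \emph{weak} if $|v_j|\le V$.
A \emph{gap} is a maximal run of non-weak sites. For $p$ consecutive non-weak
sites of total weight $W$, diagonal dominance gives
\begin{equation}\label{gap}
|D|\ge\prod(|v_j|-1)\ge2^{-p}e^W,\qquad p\le W/\ln V.
\end{equation}

We let site $j$ occupy the time interval $[\tau_j,\tau_{j+1})$, of length
$w_j$. Let $\Pb_*$ be the normalized product measure on pairs $(z,-\tau_0)$
with $0\le-\tau_0<w_0$. It is invariant under real time shifts, and its
projection to the torus has density at most $2$. The sites of a time interval
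are those whose $\tau_j$ lies in it. With $[s]=\min\{j:\tau_j\ge s\}$, define
the \emph{deficit}
\[
\Delta(s,s')=W([s],[s'])-\ln\|T_{[s],[s']}\|\in[0,\,s'-s+2\Lambda].
\]
It is superadditive. Moving an endpoint by $y$ changes it by at most
$2y+4\Lambda$. Superadditivity and (\ref{apriori}) give
\begin{equation}\label{e}
\Ex_*\Delta(0,r)\le\mathsf e\,r,\qquad \mathsf e:=1-h/\bar w\le C/\Lambda .
\end{equation}

We first show that fast growth is carried by long runs of strong sites. The
\emph{irregularity} $I$ of a block of sites is the total weight of its
non-strong sites, plus $\Lambda$ for each strong site followed within the block
by a non-strong one.

\begin{lemma}\label{count}
There is an absolute $C_0$ such that, for all $p\ge0$ and all $x_0,x_{p+1}$,
\[
\sum e^{I/500-W}C_0^{-S}\le8^{-p}.
\]
The sum is over orbit segments $x_1,\dots,x_p$ joining $x_0$ to $x_{p+1}$.
Here $W$ is the weight of the segment and $S$ is its number of strong sites.
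\end{lemma}

\begin{proof}
Represent the angles in $[-\pi,\pi)$. For each site record the quadrant of
$x_j$, whether the site is strong, \emph{low} ($|v_j|\le K^{1/3}$) or neither,
and the integer $n_j$ in
\[
K\sin x_j+(2x_j-x_{j-1}-x_{j+1})=2\pi n_j.
\]
Consider these equations on the product of the rectangles
$\pm\{-\pi/2<\operatorname{Re}x<3\pi/2,\ |\operatorname{Im}x|<2\}$, the sign
being that of $x_j$. On the boundary of the $j$th rectangle
$|K\sin x-2\pi n_j|\ge K/2$, while the bracket is bounded. By Rouch\'e's theorem
in several variables, the system has as many solutions as the decoupled one,
namely $2^p$. So at most $2^p$ segments share a record.

The record confines $x_j$ to an arc of length $O(K^{-1/2})$. For all but $O(1)$
values of $n_j$, on this arc $|v_j|\asymp\sqrt{Kk}$, where
$k=\lceil K/2\pi-|n_j|\rceil$. Sum over the records of site $1$, then of site
$2$, and so on, replacing each factor by its supremum.

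A strong site contributes at most
$CC_0^{-1}\sum_{k\le K}(Kk)^{-1/2}\le C/C_0$. If the next site is neither
strong nor low, we charge the extra factor $K^{1/500}\le e^{3w_{j+1}/500}$ to
that site. If the next site is low, then $\phi(x_{j+1})$ is within
$O(K^{-1/3})$ of a critical value. Since $x_{j+2}$ is known to $O(K^{-1/2})$,
the angle $x_j$ lies in two arcs of length $O(K^{-1/3})$. The contribution is
then $O(K^{-1/3})$, which absorbs the extra factor.

A non-strong site carries at most $e^{-0.992w_j}$. It contributes at most
\[
CV^{-0.99}+C\sum_{k\le CK^{0.98}}(Kk)^{-0.496}\le CV^{-0.99}+CK^{-0.002}.
\]
For large $C_0$, $V$ and $K$, every site contributes at most $1/16$.
\end{proof}

By the area formula, a mean over segments with $D(0,p+1)\ne0$ is the average
over $(x_0,x_{p+1})$ of such a sum, with the factor $1/|D(0,p+1)|$. Some entry
of a transfer matrix is at least half its norm. Also $S\le2r/\Lambda$ in a time
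interval of length $r$. Hence, for $r\ge A_0\Lambda$,
\begin{equation}\label{LD}
\Pb_*\bigl\{\Delta(0,r)\le10\delta r,\ I(0,r)\ge10^{-4}r\bigr\}
\le e^{10\delta r-10^{-4}r/500+O(\Lambda+r/\Lambda)}\le e^{-cr}.
\end{equation}

Next we control distortion. Let $t$ be the solution with $t_p=0$ and
$t_{p+1}=1$, so that $t_k=D(p,k)$. Put $B_k=e^{W(k,j)}$. Call $(p,j)$, with
$j\ge p+3$, \emph{hyperbolic} if the sites $j-2,j-1$ are strong and the pairs
of $t$ satisfy $|U_k|\le B_k^{-0.99}|U_j|$ for $p<k\le j$. In that case
$|U_j|\le2|t_j|$.

Such indices are supplied by the Pliss lemma. Put
$\gamma_i=w_i-\ln(|U_{i+1}|/|U_i|)\ge0$. The indices $j$ with
$\sum_{k\le i<j}\gamma_i>W(k,j)/100$ for some $k$ satisfy
\begin{equation}\label{pliss}
\textstyle\sum w_{j-1}\le100\sum\gamma_i .
\end{equation}
To see this, remove the interval $(k,j]$ of the last such index, and repeat.

Let $R_j$ be the value at $p+1$ of the solution equal to $1$ at $p$ and to $0$
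at $j$. This is the corner entry of the inverse of $H$ on the sites between $p$
and $j$.

\begin{lemma}\label{dist}
Let $(p,j)$ be hyperbolic. Keep $x_p$ fixed and add $\xi/t_j(0)$ to $x_{p+1}$,
with $\xi$ complex. The $B_k$ refer to $\xi=0$. Then:

(a) $|x_k(\xi)-x_k(0)|\le4|\xi|B_k^{-0.99}$ for $p<k<j$ and $|\xi|\le B_k^{1/3}$.

(b) For $|\xi|\le K^{0.3}$,
\[
x_j(\xi)=x_j(0)+\xi+O(K^{-0.94}|\xi|^2),\quad
\frac{t_j(\xi)}{t_j(0)}=1+O(K^{-0.94}|\xi|),\quad
\frac{t_{j-1}(\xi)}{t_j(\xi)}=O(K^{-0.98}).
\]

(c) For $|\xi|\le500$, the function $t_j(0)^2R_j(\xi)$ is within $O(K^{-25})$
of a real polynomial of degree less than $100$.
\end{lemma}

\begin{proof}
Let $\chi_k=x_k(\xi)-x_k(0)$. Variation of constants along the base orbit gives
\[
\chi_k=\xi\,\frac{t_k(0)}{t_j(0)}+\sum_{p<i<k}D(i,k)\,O(K|\chi_i|^2),\qquad
|D(i,k)|\le B_{i+1}/B_k .
\]
The first term is at most $2|\xi|B_k^{-0.99}$. The $B_i$ decrease at least
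geometrically in $i$, and $B_{j-1}\ge K^{0.99}$, $B_{j-2}\ge K^{1.98}$. For
$k<j$, by induction, the sum is at most
\[
CK|\xi|B_k^{-1}\sum_{i\le j-2}B_i^{1/3-0.98}\le K^{-1/4}|\xi|B_k^{-1}.
\]
This proves (a). For $k=j$ and $|\xi|\le K^{0.33}$, the sum is at most
$CK|\xi|^2\sum_{i<j}B_{i+1}B_i^{-1.98}=O(K^{-0.94}|\xi|^2)$. Since
$t_k(\xi)=t_j(0)\,dx_k/d\xi$, Cauchy's estimate gives (b). It also gives
$|t_k(\xi)|\le8|t_j(0)|B_k^{-0.99}$ for $k<j$ and $|\xi|\le B_k^{1/3}/2$.

For (c), let $t_j^{(l)}$ and $R^{(l)}$ be computed with $v_k(\xi)$ for $k\le l$
and $v_k(0)$ for $k>l$. Put $\tilde v_l=v_l(\xi)-v_l(0)$. With $D(l,j)$ taken
on the base orbit, the rank-one formulas are
\[
t_j^{(l)}-t_j^{(l-1)}=\tilde v_l\,t_l(\xi)D(l,j),\qquad
R^{(l)}-R^{(l-1)}=-\frac{\tilde v_l\,D(l,j)^2}{t_j^{(l)}t_j^{(l-1)}} .
\]
On the disc $|\xi|\le B_l^{1/3}/2$, the first formula gives
\[
|t_j^{(l)}/t_j(0)-1|\le CK|\xi|\sum_{k\le l}B_{k+1}B_k^{-1.98}=o(1).
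\]
So $t_j(0)^2(R^{(l)}-R^{(l-1)})$ is holomorphic there and is $O(KB_l^2)$. On
$|\xi|\le500$, its Taylor remainder after degree $99$ is $O(KB_l^{-31})$. Sum
over $l$.
\end{proof}

Growth is lost when an expanded vector turns into a contracted one. Let
$Z_r(s)$ be the event that some nonzero solution satisfies both inequalities
$|U_{[s\pm r]}|\le e^{-(1-\delta)r}|U_{[s]}|$.

\begin{lemma}\label{scarce}
$\Pb_*(Z_r(0))\le e^{-cr}$ for $r\ge A_0\Lambda$.
\end{lemma}

\begin{proof}
The event implies that $\Delta(-r,0)$ and $\Delta(0,r)$ are at most
$10\delta r$. By (\ref{LD}), we may assume that both halves have irregularity
below $10^{-4}r$. Relabel the site of the larger entry of $U_{[0]}$ as $0$, and
normalize $u_0=1$. This costs a constant factor in probability. We fix $x_0$
and estimate the length of the set of possible $x_1$.

Follow the orbit outwards from $0$ on both sides, marked $\pm$, and number the
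sites $1,2,\dots$ on each. Then $u_1^++u_1^-=v_0$. On each side let $t$ be the
solution with $t_0=0$ and $t_1=1$, so that $u_jt_{j+1}-u_{j+1}t_j=1$.

\emph{Matched indices.} Call $j$ \emph{regular} if $(0,j)$ is hyperbolic, the
sites $j,j+1$ are strong, and $|u_{j+1}|\le2K^{-0.98}|u_j|$. Each side has
weight $r+O(\Lambda)$. The pairs of $u$ fall to $Ce^{-(1-\delta)r}$, so by the
Wronskian those of $t$ rise to $ce^{(1-\delta)r}$. Thus the nonnegative
shortfalls from the maximal rates of decay and growth each total at most
$2\delta r$.

Apply (\ref{pliss}) to $t$. The condition on $u$ holds whenever site $j+1$ is
strong and the shortfall of decay there is at most $w_{j+1}/100$. There are at
least $0.999r/\Lambda$ strong sites, in at most $10^{-4}r/\Lambda+1$ runs.
Hence each side has at least $0.99r/\Lambda$ regular indices.

For regular $j$, the intervals $[\ln|t_j|,\ln|t_j|+0.6\Lambda]$ are disjoint.
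They have total length at least $0.59r$ and lie in $[-1,1.01r]$. So the unions
for the two sides overlap in length at least $0.16r$. Choose
$k=\lfloor r/(20\Lambda)\rfloor$ points of the overlap, at mutual distances at
least $2\Lambda$. They give increasing pairs of regular indices
$(j_m^+,j_m^-)$, $m\le k$, whose two values of $|t|$ agree within a factor
$K^{0.6}$. The larger value $\ell_m$ satisfies $\ell_{m+1}\ge K\ell_m$. There
are at most $(C\Lambda)^{2k}$ patterns of indices. Fix one, and let $F$ be the
set of $x_1$ that realize it with these properties.

\emph{Local claim.} If $x_1^*\in F$, the points of $F$ within $1/\ell_m$ of
$x_1^*$ lie in $C$ intervals of length $K^{-c}/\ell_m$. Here $\ell_m$ is
evaluated at $x_1^*$.

Suppose that $\ell_m$ is attained on the plus side, and use the variable $\xi$
of Lemma~\ref{dist} for that side. The variable for the minus side is
$\omega\xi$, with $K^{-0.6}\le|\omega|\le1$. Write $j$ for the selected index
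on either side, and put
\[
x^\pm=x_j^\pm,\qquad y^\pm=t_{j+1}^\pm/t_j^\pm=2+K\cos x^\pm+O(K^{-0.98}),\qquad
\alpha^\pm=\ell_m^2/(t_j^\pm)^2.
\]
Thus $\alpha^+=1+o(1)$ and $\alpha^-=\omega^{-2}(1+o(1))$. By
Lemma~\ref{dist}(c), the function $\Pi=\ell_m^2(v_0-R_j^+-R_j^-)$ is within
$O(K^{-23})$ of a polynomial $P$ of degree less than $100$ on $[-400,400]$.

On each side $u_1=R_j+1/(t_jt_{j+1})+u_{j+1}/t_{j+1}$. At a regular index the
Wronskian bounds the last term by $4K^{-0.98}/t_{j+1}^2$. Moreover
$K^{0.99}/2\le|y^\pm|\le2K$. Define
\[
G=\Pi y^+y^--\alpha^+y^--\alpha^-y^+ .
\]
The identity $u_1^++u_1^-=v_0$ then gives, on $F$,
\begin{equation}\label{Gsmall}
|G|\le C\omega^{-2}K^{-0.97},\qquad |P|\le K.
\end{equation}
We show that, on the other hand,
\begin{equation}\label{Glarge}
\sup_{[-400,400]}|G|\ge c\,\omega^{-2}K^{-0.8}.
\end{equation}
At the zeros $\xi_i$ of $y^+$ we have $|G|=\alpha^+|y^-|$ and
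\[
x^+(\xi_i)=\pi/2+i\pi+(-1)^i(2+o(1))/K,
\]
where $i$ runs over consecutive integers. Between consecutive zeros, $x^-$
changes by $\omega\pi(1+o(1))$. If $|\omega|\le1/2$, then
$|y^-|\ge c|\omega|K$ at one of the two zeros, and (\ref{Glarge}) follows.

Let $|\omega|>1/2$, and suppose that $|G|\le1/10$ throughout. Then
\[
x^-(\xi_i)=\pi/2+i'\pi+(-1)^{i'}(2+\vartheta_i)/K,\qquad|\vartheta_i|\le0.12,
\]
with integers $i'$. This forces $\omega=\varsigma+o(1)$ with $\varsigma=\pm1$,
and $i'=i_0+\varsigma i$. Regard $x^--\varsigma x^+$ as a function of $x^+$.
Its first derivative is $o(1)$. By Lemma~\ref{dist}(b) and Cauchy's estimate,
its third derivative is $O(K^{-1.2})$. If $(-1)^{i_0}=-\varsigma$, its third
difference at the points $\pi/2+i\pi$ has modulus at least $30/K$, which is
impossible.

Hence $(-1)^{i_0}=\varsigma$, and $\cos x^-=\cos x^++o(1)$. At the more than
$200$ points where $x^+\in\pi\mathbb Z$, the bound $|G|\le1/10$ now gives
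$P=(\pm2+o(1))/K$ with alternating signs. This contradicts $\deg P<100$ and
proves (\ref{Glarge}).

Consider the differential equation of order $2700$
\[
\prod_{b,b'\in\{-1,0,1\}}\Bigl(\frac d{d\xi}-\mathrm i(b+b'\omega)\Bigr)^{300}g=0.
\]
If $\sup|P|\ge K^2$, take its solution $g=P$. Otherwise, write $y^+$ as a
combination of $1,e^{\pm\mathrm i\xi}$, and $y^-$ as a combination of
$1,e^{\pm\mathrm i\omega\xi}$. The coefficients, like $\alpha^\pm$, are
holomorphic and $O(K^{1.2})$ on $|\xi|\le K^{0.3}$. Replace them by their
Taylor polynomials of degree $99$, and replace $\Pi$ by $P$. This gives a real
solution $g=G+O(K^{-20})$. In both cases, (\ref{Gsmall}) and (\ref{Glarge})
place our points of $F$ in the set $\{|g|\le CK^{-0.17}\sup|g|\}$.

The equation has bounded coefficients. So the derivatives of $g$ up to order
$2700$ are $O(\sup|g|)$, and at each point one of those of order below $2700$
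is at least $c\sup|g|$ in modulus. Thus $[-1,1]$ splits into $C$ intervals, on
each of which a fixed derivative is that large. The elementary sublevel
estimate covers the set by $C$ intervals of length $CK^{-0.17/2700}$. The claim
follows.

\emph{Nested covers.} In the window of the claim, $\ell_m$ varies by at most a
factor $2$. Cover the points of $F$ in each of the $C$ small intervals by
windows of level $m+1$, with overlap at most two. These windows have radii at
most $2/(K\ell_m)$. So the total length of the cover gains a factor $CK^{-c}$
at each level. Summing over patterns gives
$C(C\Lambda)^{2k}(CK^{-c})^{k-1}\le e^{-c'r}$.
\end{proof}

\begin{lemma}\label{trunc}
Let $r_*\ge A_0\Lambda$, and suppose that $Z_r(s)$ fails for all integers
$r\ge r_*$. Then, for $s_-\le s\le s_+$ and $C_1=10/\delta$,
\[
\Delta(s_-,s_+)\le C_1\bigl(\Delta(s_-,s)+\Delta(s,s_+)+r_*\bigr).
\]
\end{lemma}

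\begin{proof}
Let $d=\Delta(s_-,s)+\Delta(s,s_+)$, $\kappa=\Delta(s_-,s_+)-d$ and
$r=\lceil4d/\delta+r_*\rceil$. Suppose that $\kappa>2r+8\Lambda$. Then both
intervals are longer than $r$. Let $U^\pm$ be the unit vectors most contracted
from $s$ to $s_\pm$. Applying the full product to the image of $U^-$ shows that
the sine of the angle between them is at most $e^{-\kappa}$.

Going back from $s_\pm$ at the maximal rate shows that $U^\pm$ has length at
most $e^{-r+d+2\Lambda}$ at time $s\pm r$. At time $s+r$, the vector $U^-$
therefore has length at most $e^{-r+d+2\Lambda}+2e^{-\kappa+r+2\Lambda}$. This
gives $Z_r(s)$, a contradiction. Hence $\kappa\le2r+8\Lambda$.
\end{proof}

A stretch of fast growth makes its two ends nearly independent. Let $\cF$ be a
condition on the deficits of at most three time intervals lying within
$\ell/20$ of $0$. Let $\cG$ be a similar condition near $\ell$. The events
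$\cF^+,\cG^+$ are obtained by allowing errors $C\Lambda$ in these deficits.

\begin{lemma}\label{bridge}
For $\ell\ge A_0\Lambda$,
\[
\Pb_*\bigl(\cF\cap\cG\cap\{\Delta(0,\ell)\le\delta\ell\}\bigr)
\le C\,\Pb_*(\cF^+)\Pb_*(\cG^+)+e^{-c\ell}.
\]
\end{lemma}

\begin{proof}
By (\ref{LD}), assume that $I(0,\ell)<10^{-4}\ell$. For some
$p\in\{[0]-1,[0]\}$, the solution vanishing at $p$ has
$\sum\gamma_i\le\delta\ell+1$ over the stretch. The same holds in reversed time
for some $q\in\{[\ell]-1,[\ell]\}$. By (\ref{pliss}), at least half of the times
$s\in[\ell/3,2\ell/3]$ have the following property: $(p,[s])$ is hyperbolic,
and $(q,[s]-1)$ is hyperbolic in reversed time. So it suffices to bound the
probability with this property added, for each fixed $s$.

Shift time by $s$, so that the middle index is $1$. The measure $\Pb_*$ is
dominated by area times $d\tau_1/\bar w$, with $0\le\tau_1\le\Lambda+1$. We fix
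$\tau_1$ and use the coordinates $(x_0,x_1)$. Let $\cF_p$ be the set of points
where $p\in\{[-s]-1,[-s]\}$, the pair $(p,1)$ is hyperbolic, and the shifted
condition $\cF$ holds. Define $\cG_q$ likewise. We may replace these sets by
compact subsets.

By Lemma~\ref{dist}, each point of $\cF_p$ lies on an arc $x_p=\mathrm{const}$
which is a graph over $0\le x_1<2\pi$, of slope $O(K^{-0.98})$. Along the arc,
$D(p,1)$ varies by at most a factor $2$. Two such arcs are disjoint or equal.
Let $\cF_p'$ be their union. In the same way, $\cG_q'$ is a union of graphs over
$0\le x_0<2\pi$.

Two arcs of different kinds meet in $O(1)$ points. At these points the Jacobian
of $(x_0,x_1)\mapsto(x_p,x_q)$ is $D(p,1)D(0,q)(1+o(1))$ in modulus. By the area
formula, $\Pb(\cF_p')$ is comparable to $\int dx_p\sum_{\rm arcs}|D(p,1)|^{-1}$,
and similarly for $\cG_q'$. The same formula then gives
\[
\Pb(\cF_p\cap\cG_q)\le C\,\Pb(\cF_p')\Pb(\cG_q').
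\]

Along an arc of $\cF'_p$, Lemma~\ref{dist}(a) shows that the weights of the
sites $p+1,\dots,0$ change by $o(1)$ in total. So $p=[-s]+O(1)$ on $\cF'_p$, and
these sets have bounded overlap. Moreover $x_{p+1}$ changes by at most
$e^{-\ell/4}$. Within time $\ell/20+O(\Lambda)$ of site $p$, the angles
therefore change by at most $e^{-\ell/6}$. The total weights and transfer
matrices there change by $o(1)$. Hence the shifted event $\cF^+$ holds on
$\cF_p'$ for every position of the time origin within site $0$. That site has
weight at least $\Lambda/2$, so $\sum_p\Pb(\cF_p')\le C\Pb_*(\cF^+)$. The same
argument, with site $1$, applies to $\cG$. Sum over $p$ and $q$.
\end{proof}

We can now pass from one time scale to all of them. Put $r_0=A\Lambda$ and
$r_1=Nr_0$. Call time $s$ \emph{good} if $\Delta(s-r,s+r)\le2\theta r$ for all
$r\ge r_1$.

\begin{lemma}\label{scales}
For suitable absolute $N$ and $\eta$,
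\[
\Pb_*(0\text{ is not good})\le C\,\Pb_*\{\Delta(0,r_0)\ge\eta r_0\}
+C\mathsf e^2+K^{-9}.
\]
\end{lemma}

\begin{proof}
Fix a multiple $N$ of $4$ with $N\ge3000C_1^2/\theta$, and put
$\eta=\beta(3C_1)^{-6N-1}$. Below, $r$ runs over $r_0,2r_0,4r_0,\dots$. At scale
$r$, \emph{cell} $i$ is the interval $[ir,(i+1)r)$, and $\sigma_i$ is its
deficit divided by $r$. The cell is \emph{dirty} if $\sigma_i\ge\eta$, and
\emph{clean} otherwise. We take $A$ so large that the errors
$\epsilon_r=C\Lambda/r$ of Lemma~\ref{bridge} are below $\eta/16$. We also take
it so large that all exponentially small terms below sum to less than $K^{-10}$.

\emph{Intermediate cells are rare.} Let $\bar\sigma$ and $\mathrm{Var}$ be the
mean and variance of the numbers $\sigma_0,\dots,\sigma_{127}$. Write
$\Delta(0,128r)/(128r)=\bar\sigma+k$, so that $k\ge0$ and $\bar\sigma+k\le2$.
Put $m_r=\Ex_*\sigma_0\le\mathsf e$ and $s_r=\Ex_*\sigma_0^2\le2\mathsf e$. Then
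\[
\Ex_*k=m_{128r}-m_r,\qquad
\Ex_*\mathrm{Var}\le s_r-s_{128r}+4(m_{128r}-m_r).
\]
Let $u_r$ be the probability that $k\ge\eta/8$, or that two of the $128$ numbers
differ by at least $\eta/8$. The sums telescope, so $\sum_ru_r\le C\mathsf e$.

Put $b_r(x)=\Pb_*\{\eta/4+x\le\sigma_0\le4\beta-x\}$ for $x\le\eta/4$. Let
$x\ge0$. On this event, and outside the event counted by $u_r$, we have
$\sigma_{127}\ge\eta/8$ and $\Delta(r,127r)\le126\delta r$.
Lemma~\ref{bridge} and (\ref{e}) give
\[
b_r(x)\le u_r+C\mathsf e\,b_r(x-\epsilon_r)+e^{-cr}.
\]
Integrate over $0\le x\le\eta/4$, using $b_r\le C\mathsf e$ on
$[-\epsilon_r,0]$. Since $\mathsf e\to0$, the shifted integral is absorbed on
the left. Thus $b_r(\eta/4)\le C(u_r+\mathsf e^2\epsilon_r+e^{-cr})$.

\emph{The exceptional event.} Let $Q_r$ be the event that there are dirty cells
$i,i'$ in the range $[-3N,3N]$ such that
\[
i'-i>100,\qquad \min(\sigma_{i-1},\sigma_{i+1})\le\beta,\qquad
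\Delta((i+1)r,i'r)\le\delta(i'-i-1)r.
\]
With errors $\epsilon_r$ allowed, the condition near cell $i$ has probability at
most $b_r(\eta/4)+2u_r$. The condition at cell $i'$ has probability at most
$C\mathsf e$. Let $\cE_r$ be the union of $Q_r$, $Q_{2r}$ and the events
$Z_l(ir)$ with $|i|\le3N$ and integer $l\ge\eta r$. Lemmas \ref{scarce} and
\ref{bridge} yield
\begin{equation}\label{Er}
\sum_r\Pb_*(\cE_r)\le C\mathsf e^2+K^{-10}.
\end{equation}
Outside $\cE_r$, Lemma~\ref{trunc} and the choice of $\eta$ show that any run of
clean cells in the range has deficit at most $\beta r$. Consequently, no run of
$100$ or more clean cells lies between two dirty cells of the range.

\emph{Cores.} Let $\cC_r(i)$ be the event that the cells $i-1000,\dots,i+1000$
contain no $100$ consecutive clean cells. We claim that
\begin{equation}\label{core}
\cC_{2r}(0)\subset\bigl(\cC_r(0)\cap\cC_r(1)\bigr)\cup\cE_r .
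\end{equation}
Outside $\cE_r$, a run violating $\cC_r(0)$ or $\cC_r(1)$ extends to one end of
the range. It then contains $300$ consecutive cells of scale $2r$, with indices
in $[-1000,1000]$, all having $\sigma\le\beta$. On $\cC_{2r}(0)$, the first and
the third hundred each contain a dirty cell. This gives $Q_{2r}$ and proves
(\ref{core}).

Put $p_r=\Pb_*(\cC_r(0))$. By (\ref{core}) and stationarity, the probability
that exactly one of $\cC_r(0),\cC_r(1)$ holds is at most
$2(p_r-p_{2r}+\Pb_*(\cE_r))$. The sum over $r$ is at most
$2p_{r_0}+2\sum_r\Pb_*(\cE_r)$. Also
$p_{r_0}\le100\,\Pb_*\{\Delta(0,r_0)\ge\eta r_0\}$.

\emph{First passage.} If $0$ is not good, then $\Delta(-Nr,Nr)\ge\theta Nr$ at
some scale. At scale $r_0$, this requires $\cE_{r_0}$ or a dirty cell in the
range. Otherwise there is a scale $r$ with
\[
\Delta(-Nr,Nr)<\theta Nr,\qquad\Delta(-2Nr,2Nr)\ge2\theta Nr.
\]
We show that then, outside $\cE_r$, the events $\cC_r(i)$ with $|i|\le2N$
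neither all hold nor all fail. By the preceding paragraph and (\ref{Er}), this
completes the proof.

Suppose they all fail. Two dirty cells in $[-2N,2N)$ more than $2004$ apart
would have $100$ consecutive clean cells between them. So the dirty cells lie in
one block of at most $2100$ cells. Two applications of Lemma~\ref{trunc} give
$\Delta(-2Nr,2Nr)\le3000C_1^2r\le\theta Nr$, a contradiction.

Suppose they all hold. Among the cells $0,\dots,N/4-1$, one has
$\sigma<4\theta=\beta$. Let $i$ be the nearest other dirty cell among them. It
has a neighbour with $\sigma\le\beta$. Let $i'$ be a dirty cell among
$N-100,\dots,N-1$. At least $N/2$ cells lie between them, and their union has
deficit below $\theta Nr$. So $Q_r$ holds, again a contradiction.
\end{proof}

\medskip

It remains to study the shortest scale, where the islands appear. Write
$x_j=\varepsilon_j\pi/2+X_j/K$ with $\varepsilon_j=\pm1$, and keep $X_0,X_1$
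bounded as $K\to\infty$. If $|a(K)|\to\infty$, substitution in the map shows
that $|v_{-1}|$ and $|v_2|$ tend to infinity. If $a(K)\to a$ and $n$ has fixed
parity, the orbit converges to a solution of
\begin{equation}\label{H}
X_{j+1}+X_{j-1}=2X_j+\varepsilon_j(a-X_j^2/2),\qquad
\varepsilon_{j+1}=(-1)^n\varepsilon_{j-1}.
\end{equation}
In both cases $v_j\to Y_j:=2-\varepsilon_jX_j$ wherever $X_j$ stays bounded. For
the accelerator modes, this is the known reduction to the H\'enon
map~\cite{Ka83}.

\begin{lemma}\label{henon}
For every $a$, every choice of signs and almost every $(X_0,X_1)$, the equation
$\psi_{j+1}+\psi_{j-1}=Y_j\psi_j$ has no nonzero square-summable solution.
\end{lemma}

\begin{proof}
For a suitable $R$, the inequality $|X_j|\ge\max(R,|X_{j-1}|)$ implies
$|X_{j+1}|\ge X_j^2/3$, and the orbit escapes doubly exponentially. An orbit
that does not escape eventually stays in $|X|\le R$. The same holds backwards.
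By Poincar\'e recurrence, almost every orbit either stays in $|X|\le R$ for all
times or escapes in both directions.

For bounded orbits we use Pastur's argument. A square-summable solution is
unique up to a factor. The function $\psi_0^2/\|\psi\|^2$ therefore sums to $1$
along each orbit that has one. These orbits form an invariant set of finite
measure, so its measure is zero.

Near an orbit escaping in both directions, the solutions decaying at $+\infty$
and at $-\infty$ depend analytically on $(X_0,X_1)$, through convergent
continued fractions. If they are proportional on a set of positive measure, they
are proportional on a disc. Integrate the vector field $(\psi_0,\psi_1)$ there.
The differences $\chi$ between the resulting orbits and a fixed one form a
nonconstant continuous curve in $\ell^\infty$. It passes through $0$ and
consists of solutions of
\[
\chi_{j+1}+\chi_{j-1}=\chi_j(Y_j-\varepsilon_j\chi_j/2).
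\]
We show that $0$ is an isolated solution, which is a contradiction.

By the doubly exponential escape, there is $\rho\ge100$ such that no $|Y_j|$
lies in $[\rho/10,10\rho]$. Call $j$ inner if $|Y_j|<\rho/10$. There are
finitely many inner sites. Let their $\chi_j$ be complex, with
$|\chi_j|\le\rho$. By contraction, the other equations determine the remaining
$\chi_j$, of modulus at most $1$, uniquely and holomorphically. The inner
equations cannot hold if some $|\chi_j|=\rho$, because $0.4\rho^2>2\rho$. So
their solutions form a compact analytic subset of an open polydisc, and such a
set is finite.
\end{proof}

We now eliminate the non-weak sites. On them $H$ is invertible, with inverse of
norm at most $1/(V-2)$. Let $M$ be the Schur complement. It is a bounded Jacobi
matrix indexed by the weak sites. Consecutive weak sites $i<i'$ are coupled by
$-1/D(i,i')$. With $\iota(v)=v^{-1}\mathbf 1_{|v|>V}$, the continued fractions
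over the adjacent gaps give
\[
M_{00}=v_0-\iota(v_{-1})-\iota(v_1)+O\bigl(\iota(v_{-1})^2+\iota(v_1)^2\bigr).
\]
Let $\nu_i$ be the spectral measure of $M$ at a weak site $i$, and put
$q_i=\nu_i([-1/\Lambda,1/\Lambda])$. Set
\[
r_2=8r_1,\qquad\zeta=K^{-7}e^{-r_2},\qquad r_3=4\ln(1/\zeta)=O(\Lambda).
\]
Two consecutive weak sites are \emph{linked} if the gap between them, possibly
empty, has weight at most $r_3$. Otherwise their coupling is at most $\zeta^2$,
by (\ref{gap}). Let $p$ and $I$ be the length and irregularity of the gap
following site $0$. Lemma~\ref{count}, (\ref{gap}) and the area formula give,
for $B\subset[-V,V]$,
\begin{equation}\label{link}
\Ex\bigl[2^pe^{I/500};\ v_0\in B,\ 0\text{ is linked to the right}\bigr]
\le C|B|K^{-2}.
\end{equation}
Indeed, $S=O(1)$ in such a gap, and each endpoint supplies a factor $1/K$. The
same estimate holds to the left.

For a weak site $0$, let $\bar v_1$ be the value of $v_1$ obtained by moving
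$x_0$ to the nearest critical point of $\phi$, with $x_{-1}$ fixed. Then
$|v_1-\bar v_1|\le C$. Define
\[
m=\iota(v_{-1})+\iota(\bar v_1),\qquad
b=C_2\bigl((1+v_{-1}^2)^{-1}+(1+\bar v_1^2)^{-1}\bigr).
\]
We take $C_2$ so large that $|M_{00}-(v_0-m)|\le b$ and $m^2\le b$. Note that
$b\ge cK^{-2}$. On each of the two weak arcs, $m$ and $b$ depend on $x_{-1}$
only, and the mean of $b\ln(2+1/b)$ over $x_{-1}$ is $O(1/K)$. Given $x_{-1}$,
the density of $v_0$ on such an arc is $(2\pi K)^{-1}(1+O(K^{-2}))$.

Call a weak site \emph{special} if it is linked or if $|v_0-m|\le2b$. By
(\ref{link}) and the preceding remarks, special sites have density $O(K^{-2})$.

\begin{lemma}\label{seed}
We have $\Ex[q_0;\,0\text{ is special}]=o(K^{-2})$ and
$\Pb_*\{\Delta(0,r_0)\ge\eta r_0\}=o(K^{-2})$.
\end{lemma}

\begin{proof}
Fix a large number $\Gamma$, and suppose first that $|v_{\pm1}|\ge\Gamma$. Then
$\int(y-v_0)^2d\nu_0(y)\le C/\Gamma^2$. So $q_0\le C/\Gamma$ unless
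$|v_0|\le\Gamma^{-1/2}$. By (\ref{link}), linked sites of this kind contribute
$O(\Gamma^{-1/2}K^{-2})$. Those with $|v_0-m|\le2b$ contribute
$O(\Gamma^{-1}K^{-2})$, by integrating the tail of $b$.

Suppose next that $|v_1|\le\Gamma$; the case of $v_{-1}$ is symmetric. Then
$(X_0,X_1)$ is bounded, and the area element is $dX_0\,dX_1/(2\pi K)^2$. Pass to
a subsequence along which $n$ has fixed parity and $a(K)$ has a finite or
infinite limit. We claim that $q_0\to0$ for almost every $(X_0,X_1)$.

If not, the normalized spectral projection of the basis vector at $0$ has, along
a further subsequence, a zeroth entry bounded away from zero. Its image under
$M$ has norm at most $1/\Lambda$. Extend it to all sites by solving $H\psi=0$ at
the non-weak ones. Then $\|\psi\|\le2$ and $\|H\psi\|\to0$. For finite $a$, a
pointwise limit of $\psi$ is a solution excluded by Lemma~\ref{henon}. For
infinite $a$ we have $\psi_{-1},\psi_2\to0$, so $Y_0Y_1=1$, which is again a
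null condition. Dominated convergence, followed by $\Gamma\to\infty$, proves the
first assertion.

For the second, restrict $H$ to the sites of $[0,r_0)$, and subtract
$\mathrm i$ from the first and last diagonal entries. The determinant of this
matrix $\tilde H$ is at most four times the norm of the transfer matrix. Let $s$
be the smallest singular value of $\tilde H$, and let $k$ be the number of weak
sites. The inverse of the Schur complement is a submatrix of $\tilde H^{-1}$.
Hence
\[
|\det\tilde H|\ge s^k\prod_{\text{non-weak}}(|v_j|-1).
\]
By (\ref{gap}) and $\ln V\ge4/\eta$, the event $\Delta(0,r_0)\ge\eta r_0$ implies
\[
k\ln(2V/s)\ge\eta r_0/2\ge10\Lambda .
\]
If $k\ge2$, all the weak sites of the interval are linked. The
$\Pb_*$-mean of a sum over the sites of the interval is $r_0/\bar w=O(1)$ times
the mean of one term. So $k>\sqrt\Lambda$ has probability
$O(K^{-2}\Lambda^{-1/2})$.

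Let $1\le k\le\sqrt\Lambda$. Then $s\le2Ve^{-10\sqrt\Lambda}$. Take a unit
vector $\psi$ with $\|\tilde H\psi\|=s$. The imaginary part of
$\langle\psi,\tilde H\psi\rangle$ shows that both end entries of $\psi$ are at
most $\sqrt s$. Extended by zero, it satisfies $\|H\psi\|\le C\sqrt s$. Its
restriction $f$ to the weak sites then has $\|f\|\ge1/2$ and
$\|Mf\|\le C\sqrt s=o(1/\Lambda)$. By the Cauchy--Schwarz inequality,
$\sum q_i\ge1/2$, the sum being over the weak sites of the interval.

All these sites are special. Indeed, if $k=1$, then $|M_{ii}|\le CK^{-5}$,
whereas a non-special site has $|M_{ii}|\ge b\ge cK^{-2}$. The first assertion
and Markov's inequality finish the proof.
\end{proof}

Replace $v_j$ by $v_j-\mathrm i\zeta$ at the weak sites only, leaving the orbit
unchanged. Let $h_\zeta$ be the mean Lyapunov exponent of the modified transfer
matrices. At a non-weak site put $f_j=v_j-1/f_{j-1}$, omitting the last term if
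$j-1$ is weak. Define
\[
J=\Ex\bigl[\ln|f_0|;\,0\text{ is not weak}\bigr]
+\Ex\Bigl[\int\ln|y-\mathrm i\zeta|\,d\nu_0(y);\,0\text{ is weak}\Bigr].
\]

\begin{lemma}\label{mean}
We have $h\le J\le h_\zeta$ and $-o(\Lambda K^{-2})\le J-\ln(K/2)\le CK^{-2}$.
\end{lemma}

\begin{proof}
On a long block, the modified determinant is the determinant on the non-weak
sites times $\det(M'-\mathrm i\zeta)$. Here $M'$ is real symmetric, and it
differs from a compression of $M$ by rank at most two. The function
$\ln|y-\mathrm i\zeta|$ is continuous. By polynomial approximation and
Birkhoff's theorem, the growth rate of the modified determinant exists and has
mean $J$, as in the Thouless formula. This determinant is an entry of the
modified transfer matrix, so $J\le h_\zeta$. It dominates the unmodified
determinant, and each entry of $T_{k,j}$ is such a determinant, so $h\le J$.

Write $\iota_j=\iota(v_j)$. At a non-weak site,
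\[
\ln|f_0|=\ln|v_0|-\iota_0\iota_{-1}
+O(\iota_0^2\iota_{-1}^2+\iota_{-1}^2\iota_{-2}^2).
\]
We have $\Ex\iota_0^2=O(1/K)$. Also $\Ex\iota_0=O(1/K)$, because $v_0$ and
$4-v_0$ have the same law and $\iota(v)+\iota(4-v)=O((1+v^2)^{-1})$. Neighbours
are independent, so replacing $\ln|f_0|$ by $\ln|v_0|$ costs $O(K^{-2})$.

At weak sites, replacing $\ln|v_0|$ by $\ln|v_0-m|$ also costs $O(K^{-2})$. This
follows from $\int_{-V}^V(\ln|v-m|-\ln|v|)\,dv=O(m^2)$ and $m^2\le b$. At a
non-special site, both couplings are at most $\zeta^2$, and so
\[
\int\ln|y-\mathrm i\zeta|\,d\nu_0=\ln|v_0-m|+O\bigl(b/|v_0-m|\bigr).
\]
Integrated over $|v_0-m|>2b$, this error has mean $O(K^{-2})$.

The mean of $\bigl|\ln|v_0-m|\bigr|$ over special sites is $O(K^{-2})$ as well.
On $|v_0-m|\le2b$, integrate directly. Elsewhere, $m^2\le b$ gives
$|v_0-m|\ge\frac12\min(|v_0|,v_0^2)$, and (\ref{link}) applies. Altogether,
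\[
J=\ln\frac K2+O(K^{-2})
+\Ex\Bigl[\int\ln|y-\mathrm i\zeta|\,d\nu_0;\,0\text{ is special}\Bigr].
\]
The integral lies between $-\ln\Lambda-C\Lambda q_0$ and $C$. Now use
Lemma~\ref{seed}.
\end{proof}

\medskip

\emph{Proof of part (i) of the theorem.} Let
$\mathsf p=\Pb_*(0\text{ is not good})$. We show that
\begin{equation}\label{compare}
h_\zeta\le h+C\Lambda(\mathsf p+K^{-5}).
\end{equation}
The number $\ln\|T_{k,l}\|$ is half the distance between two points of the
hyperbolic plane. So the products
\[
(k|l)_j=\tfrac12\bigl(\ln\|T_{j,k}\|+\ln\|T_{j,l}\|-\ln\|T_{k,l}\|\bigr)
\]
obey Gromov's inequality $(k|l)_j\ge\min\{(k|i)_j,(i|l)_j\}-C$.

Let $0$ be good, and take $j=[0]$ and $l\ge l_0=[r_1]$. Join $l_0$ to $l$ by the
chain $l_i=[2^ir_1]$, with its last term replaced by $l$. Goodness gives
$(l_i|l_{i+1})_j\ge0.9\cdot2^ir_1$, and hence $(l_0|l)_j\ge r_1/2$. Likewise
$(k_0|k)_j\ge r_1/2$ for $k\le k_0=[-r_1]$. But $(k_0|l_0)_j\le\theta r_1$, so
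$(k|l)_j\le\theta r_1+2C$. If $k$ or $l$ is closer to $j$, the product is at
most $r_1+2\Lambda$ trivially. Moving the base point, we obtain
\begin{equation}\label{super}
\|T_{k,j}\|\,\|T_{j,l}\|\le e^{r_2}\|T_{k,l}\|\qquad(k\le j\le l)
\end{equation}
for every site $j$ within time $2r_1$ of a good time.

Divide time into blocks of length $r_1$, and call a block good if its starting
time is good. On a run of good blocks, expand the modified product in powers of
$\zeta$. By (\ref{super}), its norm exceeds the unmodified norm by at most a
factor $1+\zeta K^2e^{r_2}=1+K^{-5}$ per site. On a bad block, its norm is at
most $e^{2r_1}$. Finally, apply (\ref{super}) at both ends of each run. The
product of the unmodified norms of the runs exceeds the norm of the whole
product by at most $e^{2r_2}$ per run. The mean fraction of bad blocks is
$\mathsf p$, and (\ref{compare}) follows.

Lemma~\ref{mean}, (\ref{compare}) and the value of $\bar w$ give
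$\mathsf e\le C/(K\Lambda)+C\mathsf p$. Lemmas \ref{scales} and \ref{seed} give
$\mathsf p\le o(K^{-2})+C\mathsf e^2$. Since $\mathsf e\to0$ by (\ref{e}), we
conclude that
\begin{equation}\label{final}
\mathsf e=O\bigl(1/(K\Lambda)\bigr),\qquad\mathsf p=o(K^{-2}).
\end{equation}
Part (i) now follows from Lemma~\ref{mean} and (\ref{compare}).

\medskip

\emph{Proof of part (ii).} Let $\hat w$ be the time average of $w_j$. Put
$\Sigma=\{\lambda>(1-\delta)\hat w\}$, and let $\cN$ be its complement. Almost no
time on an orbit in $\cN$ is good. Hence
\begin{equation}\label{outside}
\Ex[\lambda;\cN]\le\Ex[w_0;\cN]\le\bar w\,\mathsf p=o(\Lambda K^{-2}).
\end{equation}

By Pesin's theory~\cite{P77,BP07}, $\Sigma$ is a countable union of ergodic
components of positive measure. In each of them,
$\Delta(0,\ell)\le\delta\ell$ with conditional probability tending to one. The
proof of Lemma~\ref{bridge} then gives a subset of the component, of measure
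bounded below as $\ell\to\infty$, whose points carry both kinds of arcs. So a
set of positive measure carries them for arbitrarily large $\ell$. Limits of
these arcs lie in the unstable and stable manifolds, by Lemma~\ref{dist}(a).

Any unstable arc of one component crosses any stable arc of another
transversally. Almost every unstable manifold belongs to its own component, up
to zero length, and the stable lamination is absolutely continuous. So the two
components have the same forward averages and coincide, by Hopf's argument. Thus
$\Sigma$ is ergodic. Part (i) and (\ref{outside}) give the formula for $\mu L$.

To estimate $1-\mu$, note that on $\cN$ the event $\cC_r(0)$ holds with
probability tending to one as $r\to\infty$. By (\ref{Er}), (\ref{core}) and
(\ref{final}),
\[
\Pb_*\bigl(\cN\setminus\cC_{r_0}(0)\bigr)=O(K^{-2}\Lambda^{-2}).
\]
By (\ref{gap}), a cell of scale $r_0$ lying inside a gap is clean. So
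$\cC_{r_0}(0)$ fails whenever time $0$ lies in a gap of weight greater than
$r_3$. Therefore the points of $\cN$ whose site $0$ lies in such a gap, or just
before one, have area $O(K^{-2}/\Lambda)$. At all other points of $\cN$, site
$0$ is linked to the right or lies in a gap between linked sites. By
(\ref{link}), these points have area $O(K^{-2})$. Hence $1-\mu=O(K^{-2})$, and
$L=\mu L+(1-\mu)L$ gives the formula for $L$.

\medskip

\emph{Proof of part (iii).} Let $n$ be even, $1/2\le a\le3/2$, and take all
$\varepsilon_j=1$. The map (\ref{H}) has the elliptic fixed point $X=\sqrt{2a}$,
whose rotation angle $\varphi$ satisfies $2\cos\varphi=2-\sqrt{2a}$. Thus
$0<\varphi<\pi/2$, and there is no resonance of order at most four. For
oscillations of amplitude $\varrho$ and frequency $\Omega$, the Lindstedt
expansion to third order gives
\[
2\cos\Omega-2\cos\varphi=
\frac{(1+4\cos\varphi)\,\varrho^2}{16(1-\cos\varphi)(1+2\cos\varphi)}+\dots,
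\]
so the twist is nonzero. In the variables $X$, the standard map converges to
(\ref{H}) with all derivatives. Moser's twist theorem~\cite{SM71} and
compactness in $a$ give an invariant disc whose normalized area lies between
$cK^{-2}$ and $CK^{-2}$. Since $\Sigma$ is ergodic and has larger measure, it
misses this disc up to a null set. Hence $1-\mu\ge cK^{-2}$.

For the second statement, fix a large $\Gamma$ and consider the points of $\cN$
with $|v_0|>e^\Gamma$. Site $0$ then lies in a gap of weight greater than
$\Gamma$. Gaps heavier than $r_3$ contribute area $o(K^{-2})$, as shown above.
Linked gaps containing a strong site have frequency $o(K^{-2})$ in $\cN$, by
(\ref{outside}). By (\ref{link}) and the Cauchy--Schwarz inequality, they too
contribute $o(K^{-2})$. The remaining gaps have $I>\Gamma$, and contribute at
most $Ce^{-\Gamma/500}K^{-2}$.

For large $K$, every orbit has $|v_j|>e^\Gamma$ for some $|j|\le\Gamma$. This is
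immediate if $|a|\to\infty$. For a finite limit $a\le-9$, equation (\ref{H})
gives
\[
|X_{j+1}|+|X_{j-1}|\ge\max\bigl(2|X_j|+1,\ X_j^2/2-2|X_j|\bigr).
\]
So in one time direction $|X_j|$ increases and exceeds $2e^\Gamma$ within
$O(\ln\Gamma)$ steps. By the invariance of $\cN$,
\[
\limsup K^2(1-\mu)\le C(2\Gamma+1)e^{-\Gamma/500}.
\]
Letting $\Gamma\to\infty$ completes the proof of the theorem. \qed

\medskip

The proof explains why $\mu$ and $L$ are anticorrelated. Chirikov's average
$\Ex\ln|v_0|$ is taken over the whole torus, islands included. An island of area
of order $K^{-2}$ lies where $v_j$ is bounded. It contributes $O(K^{-2})$ both
to this average and to the entropy, and Lemma~\ref{mean} shows that their
difference is insensitive to it. Thus $\ln(K/2)$ approximates the entropy more
accurately than it approximates $L$. The exponent $L$ is an average over the
chaotic domain alone, and it rises when a region of low expansion leaves that
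domain. This applies equally to the growth and to the decay of an island.

Several questions remain open. We have not shown that $h(K)$ is continuous or
monotone, and the theorem says nothing about moderate $K$. The lower error
$o(K^{-2}\ln K)$ comes with no rate, because Lemma~\ref{henon} is qualitative.
The computations of~\cite{S04,TL07} suggest that the true error is $O(K^{-2})$,
as in our upper bound.

To summarize, the entropy of the standard map is $\ln(K/2)+o(K^{-2}\ln K)$ for
all large $K$, including the resonant values. One ergodic domain fills the torus
up to measure $O(K^{-2})$. The birth and disappearance of the accelerator-mode
islands change its Lyapunov exponent by an amount of order $K^{-2}\ln K$, and
change the entropy by a vanishing fraction of that amount. In this precise
sense, the perturbations observed in~\cite{S04} are isentropic.

\end{document}
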